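\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\title{K3-fibred $G_2$-manifolds and maximal submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Baraglia showed that semi-flat $G_2$-manifolds, which are fibred by coassociative $4$-tori, correspond to maximal spacelike $3$-submanifolds of $\R^{3,3}$. We extend the correspondence to the other compact hyperk\"ahler fibre, the K3 surface. We prove that a family of hyperk\"ahler K3 surfaces over an open $3$-manifold is, over every relatively compact subset, a collapsing limit of torsion-free $G_2$-structures with coassociative fibres if and only if its period map into $\R^{3,19}$ is maximal. Monodromy is allowed, and the holonomy is the whole of $G_2$ whenever the maximal submanifold is not a cylinder. The existence of these structures was previously known at the level of formal power series, by work of Donaldson.
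\end{abstract}

\section{Introduction}

A coassociative fibration of a $G_2$-manifold has a period map from its base to the second cohomology of the fibre, and one would like to recover the $G_2$-structure from this map. When the fibres are the orbits of a $T^4$-action this was done by Baraglia \cite{bar}. A spacelike immersion $u:B\to H^2(T^4,\R)\cong\R^{3,3}$ of a $3$-manifold defines a closed $G_2$-structure $dvol_B+du$ on $B\times T^4$. His theorem says that it is torsion-free exactly when $u$ has zero mean curvature, and that every semi-flat $G_2$-manifold is locally of this kind. We call such an immersion \emph{maximal}; in \cite{bar} it is called minimal.

The only other compact hyperk\"ahler $4$-manifold is the K3 surface. It has no continuous symmetries, so the equations no longer reduce to the base. Donaldson \cite{don1} proposed that maximal submanifolds of $H^2(K3,\R)\cong\R^{3,19}$ should nevertheless describe K3 fibrations in the limit of small fibres, and over a ball he solved the equations as a formal power series in the size of the fibres. Later work on this limit \cite{ds,li1,li2} uses the formal or approximate structures, and in \cite[Section 1.3]{li2} their perturbation to torsion-free ones is described as a hope. Bryant's embedding theorem \cite{bry2} does give torsion-free K3 fibrations, but only in an unspecified neighbourhood of a single fibre.

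Our main result, Theorem \ref{main}, supplies the perturbation. Let $u$ be the period map of a family of hyperk\"ahler K3 surfaces over an open $3$-manifold $B$. If $u$ is maximal, then over any relatively compact $U\subset B$ and for all small $\e$ there is a torsion-free $G_2$-structure with coassociative fibres whose metric is $(1+O(\e^2))(g_B+\e^2g_f)$, where $g_f$ is the hyperk\"ahler metric of the fibres. Conversely, if such structures exist then $u$ is maximal. There is no restriction on the size, topology or monodromy of $U$. The theorem concerns smooth fibres, and it does not produce compact or complete examples.

We build a solution up to all orders in $\e$ and correct it using an inverse of the linearised operator which grows at most polynomially in $\e^{-1}$. This is the scheme of Fine \cite{fine} for K\"ahler metrics; see \cite{fhn} for $G_2$-metrics with collapsing circle fibres. Here the base has a boundary and the equations are overdetermined, so the boundary conditions must allow the gauge-fixing term to be removed afterwards. We use those introduced by Donaldson in \cite{don2}. He proved that they are elliptic, but in general they have a kernel. The main new ingredient is a coercivity estimate for this problem which is uniform as the fibres collapse.

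In Section \ref{fib} we set up K3 fibrations and their rescaling. Section \ref{approx} constructs the approximate solutions and Section \ref{lin} proves the uniform estimate. In Section \ref{constr} we solve the nonlinear equation, recover the coassociative fibres and determine the holonomy, which gives the theorem. We finish in Section \ref{further} with some further questions.

\section{$G_2$-structures and hyperk\"ahler fibrations}\label{fib}

We review the $G_2$-identities that we need and then the description of K3 fibrations in \cite{don1}.

\subsection{Closed $G_2$-structures}

A $3$-form $\phi$ is \emph{positive} if at each point there is a coframe in which
\begin{equation}\label{std}
\phi=e^{123}+\sum e^i\wedge\omega_i,\qquad \Theta(\phi):=*\phi=e^{4567}+\sum e^{jk}\wedge\omega_i,
\end{equation}
where $\omega_1=e^{45}+e^{67}$, $\omega_2=e^{46}-e^{57}$, $\omega_3=-e^{47}-e^{56}$. Whenever $e^{jk}$ appears in a sum over $i$, the triple $(i,j,k)$ is cyclic. The structure is torsion-free if $\phi$ and $\Theta(\phi)$ are closed. The following facts are in \cite{bry3,joy}.
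\begin{enumerate}
\item[(G1)] We have $\beta\wedge\phi=2*\beta$ on $\Lambda^2_7=\{\iota_Y\phi\}$. On $\Lambda^2_{14}$ we have $\beta\wedge\phi=-*\beta$ and $\beta\wedge\Theta(\phi)=0$.
\item[(G2)] The derivative of $\Theta$ is $J=*(\frac43\pi_1+\pi_7-\pi_{27})$.
\item[(G3)] If $d\phi=0$ then $\tau=*d\Theta(\phi)$ lies in $\Omega^2_{14}$. Equivalently $d\Theta(\phi)\wedge\iota_Y\phi=0$ for all $Y$.
\item[(G4)] If $\phi$ is torsion-free then the Hodge Laplacian $\Delta$ commutes with $\pi_{14}$.
\end{enumerate}

\begin{lem}\label{linear}
Let $d\phi=0$, $\alpha\in\Omega^2_{14}$ and $\xi=d^*\alpha$. Then for every $1$-form $b$,
\begin{gather}
\langle d\alpha,*(b\wedge\phi)\rangle=\langle\xi,b\rangle,\label{seven}\\
\pi_{14}\left(*dJd\alpha+\tfrac32d\xi\right)=\pi_{14}\Delta\alpha-\tfrac13\langle\alpha,\tau\rangle\tau.\label{lineq}
\end{gather}
If $\tau=0$ and $\xi=0$ then $*dJd\alpha=\Delta\alpha$.
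\end{lem}
\begin{proof}
Differentiating $\alpha\wedge\phi=-*\alpha$ gives $d\alpha\wedge\phi=-*\xi$, which is \eqref{seven}. As $|b\wedge\phi|^2=4|b|^2$, it follows that $\pi_7d\alpha=\frac14*(\xi\wedge\phi)$. Differentiating $\alpha\wedge\Theta(\phi)=0$ gives $\pi_1d\alpha=f\phi$ with $f=-\frac17\langle\alpha,\tau\rangle$. Hence $Jd\alpha=-*d\alpha+\frac12\xi\wedge\phi+\frac73f\Theta(\phi)$ and
\[
*dJd\alpha=d^*d\alpha+\tfrac12*(d\xi\wedge\phi)+\tfrac73*(df\wedge\Theta(\phi))+\tfrac73f\tau.
\]
The third term lies in $\Omega^2_7$, and the remaining claims follow from (G1).
\end{proof}

\subsection{Hyperk\"ahler fibrations}

Let $\pi:X\to B$ be a smooth fibre bundle over a connected $3$-manifold, with fibres $X_t$ diffeomorphic to the K3 surface. Let $\cH$ be the bundle with fibres $H^2(X_t,\R)$ and $D$ its flat connection.

\begin{defn}
A \emph{hyperk\"ahler fibration} is such a bundle with a smooth family $\omega$ of linear maps $T_tB\to\Omega^2(X_t)$ such that
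\begin{enumerate}
\item[(a)] $\omega$ maps $T_tB$ isomorphically onto the span of the K\"ahler forms of a hyperk\"ahler metric $g_f$ of unit volume on $X_t$;
\item[(b)] the $\cH$-valued $1$-form $[\omega]$ is closed.
\end{enumerate}
Locally $[\omega]=du$, and $u:B\to H^2(K3,\R)$ is the \emph{period map}.
\end{defn}

Give $B$ the metric with $2g_B(Y,Z)=u_*Y\cdot u_*Z$. For an orthonormal frame $e_i$ the forms $\omega_i=\omega(e_i)$ satisfy $\omega_i\wedge\omega_j=2\delta_{ij}\mu$, where $\mu$ is the volume form of $g_f$. Orient $B$ so that the $\omega_i$ are pointwise as in \eqref{std}, and let $\lambda=e^{123}$.

We identify $\cH$ with the bundle of harmonic $2$-forms on the fibres, with the $L^2$ inner product. Then $\cH=u_*TB\oplus\cH^-$, where the normal bundle $\cH^-$ consists of the anti-self-dual forms. Let $A_{ij}\in\cH^-$ be the second fundamental form of $u$ and $\kappa=\sum A_{ii}$ its mean curvature. Writing $\nabla$ for the induced connections on $TB$ and $\cH^-$, we have
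\begin{equation}\label{gw}
D_i\Big(\sum_j v_j\omega_j+w\Big)=\sum_j\big(\nabla_iv_j+\tfrac12\langle w,A_{ij}\rangle\big)\omega_j+\nabla_iw+A(e_i,v).
\end{equation}
If $u$ is maximal, that is $\kappa=0$, then the Gauss and Codazzi equations give
\begin{equation}\label{gc}
2\,\mathrm{Ric}(v,v)=\sum_i|A(e_i,v)|^2,\qquad \sum_i\nabla_iA_{ij}=0.
\end{equation}

A connection on $X\to B$ splits forms into types $(p,q)$, where $p$ is the horizontal degree and $q$ the vertical degree. Then $d=d_f+d_H+F$, with components of bidegrees $(0,1)$, $(1,0)$ and $(2,-1)$. Here $F$ is algebraic, $d_fd_H+d_Hd_f=0$ and $d_H^2+d_fF+Fd_f=0$. Stokes' theorem holds for $d_f$ and $d_H$ separately. We use the following result of Donaldson \cite[Lemmas 2 and 5]{don1}:
\begin{quote}
\emph{A hyperk\"ahler fibration has a unique connection for which $d_H\omega=0$ and $d_H\mu=0$, where $\omega=\sum e^i\wedge\omega_i$.}
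\end{quote}
We fix this connection and put
\[
\Phi_0=\lambda+\omega,\qquad\Theta_0=\Theta(\Phi_0)=\mu+\sum e^{jk}\wedge\omega_i,\qquad g_0=g_B+g_f.
\]
Let $\Pi$ be the fibrewise $L^2$ projection onto $\ker d_f\cap\ker d_f^*$. We call forms in its image \emph{fibrewise harmonic}. They have even vertical degree, because $b_1(K3)=b_3(K3)=0$. If $\gamma\in\Omega^{p,2}$ is $d_f$-closed then so is $d_H\gamma$, and $\Pi d_H\gamma$ represents the $D$-exterior derivative of $[\gamma]$.

For each $t$, the form $\Phi_0$ defines a torsion-free structure on the product $T_tB\times X_t$. On translation-invariant forms its exterior derivative is $d_f$. By (G4), $\Pi$ therefore commutes with $\pi_{14}$. The fibrewise harmonic sections of $\Lambda^2_{14}$ are the forms
\begin{equation}\label{low}
\sum v_i(\omega_i-2e^{jk})+w,\qquad v\in\Gamma(TB),\quad w\in\Gamma(\cH^-).
\end{equation}

\subsection{Rescaling the fibres}

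For $0<\e\le1$ let $R_\e$ multiply forms of type $(p,q)$ by $\e^q$. It is induced by an automorphism of $TX$, so it commutes with $\Theta$, and
\[
d_\e:=R_\e^{-1}dR_\e=\e^{-1}d_f+d_H+\e F.
\]
Thus $\phi=R_\e\Phi$ is torsion-free if and only if $d_\e\Phi=0$ and $d_\e\Theta(\Phi)=0$. Any identity for $(\phi,d)$, including Stokes' theorem, holds verbatim for $(\Phi,d_\e)$. The metric of $R_\e\Phi_0=\lambda+\e^2\omega$ is $g_B+\e^2g_f$.

All Sobolev and H\"older norms are those of the fixed metric $g_0$. We write $O(\e^k)$ for a family of tensors bounded by $C_l\e^k$ in $C^l$ for every $l$. We write $O(\e^\infty)$ if this holds for every $k$.

The $(3,1)$-form $F\omega$ is $d_f$-closed, so there is a unique $\lambda_1\in\Omega^{3,0}$ with $d_f\lambda_1=-F\omega$ and $\Pi\lambda_1=0$. Then
\begin{equation}\label{first}
d_\e(\Phi_0+\e^2\lambda_1)=0,\qquad d_\e\Theta(\Phi_0+\e^2\lambda_1)=d_H\Theta_0+O(\e).
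\end{equation}
Now $d_H\Theta_0=\lambda\wedge G$, where $G$ is closed on each fibre and represents $\kappa$. By \eqref{first} and (G3) we have $G\wedge\omega_i=0$, so $G$ is anti-self-dual and hence harmonic. This recovers \cite[Lemma 6]{don1}:
\begin{equation}\label{mean}
d_H\Theta_0=\lambda\wedge\kappa.
\end{equation}

\begin{rem}
For a family of flat tori the same definitions make sense with $F=0$ and $\lambda_1=0$. Then \eqref{mean} shows that $\lambda+\e^2\omega$ is torsion-free exactly when $\kappa=0$, which is the criterion of \cite{bar}. For K3 fibres the terms involving $F$ have to be dealt with.
\end{rem}

\section{Approximate solutions}\label{approx}

From here until the end of Section \ref{fibres} we assume that $B$ is compact and connected with non-empty smooth boundary, and that $u$ is maximal. Over a ball the following is essentially \cite[Proposition 3]{don1}. We give a proof which applies to any such $B$.

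\begin{prop}\label{formal}
For small $\e$ there are positive $3$-forms $\Phi_\e=\Phi_0+O(\e^2)$ on $X$, with an asymptotic expansion in powers of $\e$, such that
\[
d_\e\Phi_\e=0,\qquad\Phi_\e^{0,3}=0,\qquad d_\e\Theta(\Phi_\e)=O(\e^\infty).
\]
\end{prop}
\begin{proof}
Call a polynomial $Z$ in $\e$ with coefficients in $\Omega^3(X)$ \emph{admissible} if $d_\e Z=0$ and $Z^{0,3}=0$. Suppose that $\Phi=\Phi_0+O(\e^2)$ is admissible and
\[
d_\e\Theta(\Phi)=\e^kE+O(\e^{k+1}),\qquad k\ge1.
\]
By \eqref{first} and \eqref{mean} this holds for $\Phi_0+\e^2\lambda_1$ with $k=1$. We show how to remove $E$ by adding an admissible polynomial divisible by $\e^{\max(k,2)}$. Throughout the proof $*$ and $J$ are those of $\Phi_0$.

From $d_\e^2=0$ we get $d_fE=0$, and from (G3) we get $*E\in\Omega^2_{14}$. Identifying vectors and covectors on $B$, \eqref{low} gives
\begin{equation}\label{PiE}
\Pi E=\lambda\wedge\Big(\sum v_i\omega_i+w\Big)-2v\wedge\mu
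\end{equation}
for some $v$ and $w$. Note that
\begin{equation}\label{Jl}
J\lambda=\tfrac13\sum e^{jk}\wedge\omega_i-\tfrac23\mu.
\end{equation}

\emph{Step 1: removing $\Pi E$.} When $k=1$ we have $E=F\mu+d_fJ\lambda_1$. This has type $(2,3)$, so $\Pi E=0$ already. Let $k\ge2$. The fibre integral of the $(1,4)$-part of $d_\e\Theta(\Phi)$ is the differential of the function $\int_{X_t}\Theta(\Phi)^{0,4}$. Hence $v$ is exact, and we choose $f\in C^\infty(B)$ with $df=-3v$. We also solve
\[
\nabla^*\nabla s+\tfrac12\sum\langle s,A_{ij}\rangle A_{ij}=w,\qquad s|_{\partial B}=0
\]
for $s\in\Gamma(\cH^-)$, which is possible because the operator is positive.

As $d_Hs$ is $d_f$-closed, there is $\beta\in\Omega^{1,1}$ with $d_Hs+d_f\beta=\Pi d_Hs$. The polynomial
\[
Z=d_\e(s+\e\beta)+f\lambda=Z_0+\e Z_1+\e^2Z_2
\]
is admissible. By \eqref{gw},
\[
Z_0=\sum_ie^i\wedge\Big(\nabla_is+\sum_lc_{il}\omega_l\Big)+f\lambda,\qquad c_{il}=\tfrac12\langle s,A_{il}\rangle.
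\]
Since $c$ is symmetric and trace-free, the first sum lies in $\Omega^3_{27}$. Therefore
\[
JZ_0=\sum_ie^{jk}\wedge\Big(\nabla_is-\sum_lc_{il}\omega_l\Big)+fJ\lambda,
\]
which is $d_f$-closed. We have $\Theta(\Phi+\e^kZ)=\Theta(\Phi)+\e^kJZ+O(\e^{k+2})$, so adding $\e^kZ$ to $\Phi$ changes $E$ by $d_HJZ_0+d_fJZ_1$.

By \eqref{gw}, \eqref{mean} and \eqref{Jl}, the image of this change under $\Pi$ has $(1,4)$-part $-\frac23df\wedge\mu=2v\wedge\mu$. Its component in $\lambda\wedge\cH^-$ is
\[
\lambda\wedge\Big(-\nabla^*\nabla s-\sum c_{il}A_{il}\Big)=-\lambda\wedge w.
\]
The new $\Pi E$ is again of the form \eqref{PiE}, now with $v=0$ and $w=0$. So it vanishes.

\emph{Step 2: removing $E$ when $\Pi E=0$.} We work on the products $T_tB\times X_t$. Let $\alpha$ be the solution of $\Delta_f\alpha=*E$ with $\Pi\alpha=0$, where $\Delta_f$ is the Laplacian of the fibres. Then $\alpha\in\Omega^2_{14}$ by (G4), and $d_f^*\alpha=0$ because $d_fE=0$. Lemma \ref{linear} gives $d_fJd_f\alpha=E$.

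By Hodge theory on the fibres, $\alpha^{0,2}=d_fb+\iota_Y\omega$ for some $b\in\Omega^{0,1}$ and some horizontal vector field $Y$ on $X$. Put $\alpha'=\alpha-d_fb-\iota_Y\Phi_0$, which has no $(0,2)$-part. On the product we have $Jd\iota_Y\Phi_0=\mathcal L_Y\Theta_0$, which is closed, so $d_fJd_f\alpha'=E$ as well. The polynomial $-\e^{k+2}d_\e\alpha'$ is admissible and divisible by $\e^{k+1}$. Adding it to $\Phi$ changes $d_\e\Theta(\Phi)$ by $-\e^kE+O(\e^{k+1})$.

This completes the induction. Finally we sum the corrections as in Borel's lemma, multiplying the $k$-th by $\chi(\e/\e_k)$, where $\chi$ is a cut-off function and $\e_k\to0$ sufficiently fast. For each $\e>0$ the sum is finite, $d_\e$-closed and without $(0,3)$-part.
\end{proof}

\section{The linear boundary value problem}\label{lin}

We write the boundary value problem of \cite{don2} in weak form and prove that it is coercive uniformly in $\e$. The proof has two parts: a G\aa rding inequality, and a computation on fibrewise harmonic forms.

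\subsection{Boundary conditions}

For the moment let $\phi$ be any closed positive form on $X$. Let $\nu$ be the outward unit normal of $\partial X$, identified with a $1$-form, and let $\sigma=\iota_\nu\phi$. Write $*_6$ for the Hodge star of $\partial X$. Let $\cW$ be the space of $H^1$ sections $\alpha$ of $\Lambda^2_{14}$ which along $\partial X$ satisfy
\begin{equation}\label{bc}
\alpha=\tfrac32\pi_{14}(\nu\wedge a)=\nu\wedge a-\tfrac12*_6(a\wedge\phi),\qquad a=\iota_\nu\alpha.
\end{equation}
This says that $\alpha$ takes values in a subbundle of rank $6$ along the boundary. For $\alpha,\beta\in\cW$, with $a=\iota_\nu\alpha$ and $b=\iota_\nu\beta$, put
\begin{gather*}
N(\alpha,\beta)=(d\alpha,d\beta)+(d^*\alpha,d^*\beta),\qquad
T(\alpha,\beta)=\int_{\partial X}b\wedge da\wedge\phi,\\
S(\alpha,\beta)=-\tfrac12\int_{\partial X}b\wedge\alpha\wedge d\sigma,\qquad Q=N-\tfrac14T+S.
\end{gather*}
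Round brackets denote the $L^2$ product, and we write $N(\alpha)$ for $N(\alpha,\alpha)$ and so on. The next formula is a variant of \cite[Proposition 5]{don2}.

\begin{lem}\label{green}
For $\alpha\in\cW\cap H^2$ and $\beta\in\cW$,
\[
(\Delta\alpha,\beta)=Q(\alpha,\beta)+\tfrac32\int_{\partial X}\langle d^*\alpha,b\rangle.
\]
\end{lem}
\begin{proof}
Green's formula gives
\[
(\Delta\alpha,\beta)=N(\alpha,\beta)+\int_{\partial X}\big(\langle d^*\alpha,b\rangle-\langle d\alpha,\nu\wedge\beta\rangle\big).
\]
We use two algebraic identities,
\[
\nu\wedge\beta=-\tfrac12\big(*(b\wedge\phi)+*_6(b\wedge\sigma)\big),\qquad(\alpha\wedge\sigma)|_{\partial X}=-\tfrac12(a\wedge\phi)|_{\partial X}.
\]
As $G_2$ is transitive on orthonormal pairs, it suffices to check them for $\nu=e^1$ and $a=b=e^2$, when $\alpha=\beta=e^{12}-\frac12\omega_3$. By the first identity and \eqref{seven},
\[
-\int_{\partial X}\langle d\alpha,\nu\wedge\beta\rangle=\tfrac12\int_{\partial X}\langle d^*\alpha,b\rangle-\tfrac12\int_{\partial X}d\alpha\wedge b\wedge\sigma.
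\]
By the second, $d\alpha\wedge b\wedge\sigma=\frac12b\wedge da\wedge\phi+b\wedge\alpha\wedge d\sigma$ on $\partial X$.
\end{proof}

\subsection{A G\aa rding inequality}

Let $\cW_\e$ and $Q_\e$ be the space and the form defined by $(\Phi_\e,d_\e)$. We compare them with a model. Let $\cW_0,N_0,T_0,S_0,Q_0$ be defined by the same formulas using $\Phi_0$, with $d$ replaced by
\[
d'=\e^{-1}d_f+d_H.
\]
The forms $N_0$ and $T_0$ still depend on $\e$. The form $S_0$ does not, because $\sigma_0=\iota_\nu\Phi_0$ is $d_f$-closed. Put $\cD\alpha=(d'\alpha,d'^*\alpha)$, so that $N_0(\alpha)=\|\cD\alpha\|^2$.

Fix a metric connection $\nabla$ on $(X,g_0)$ which preserves the splitting of $TX$, and define
\[
\|\alpha\|_\e^2=\|\alpha\|^2+\sum_{i=1}^3\|\nabla_i\alpha\|^2+\e^{-2}\big(\|d_f\alpha\|^2+\|d_f^*\alpha\|^2\big),
\]
where $\|\cdot\|$ is the $L^2$ norm. The elliptic estimate on the fibres and the trace inequality give
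\begin{equation}\label{trace}
\|\alpha\|_{H^1}\le C\|\alpha\|_\e,\qquad\|\alpha\|^2_{L^2(\partial X)}\le C\|\alpha\|\|\alpha\|_\e.
\end{equation}
Here and below the constants are independent of $\e$.

Since $\Phi_\e=\Phi_0+O(\e^2)$, there is a bundle isomorphism $1+O(\e^2)$ between the two bundles $\Lambda^2_{14}$ which matches the subbundles \eqref{bc}. We use it to identify $\cW_\e$ with $\cW_0$. Then $d_\e$ and its adjoint differ from $d'$ and $d'^*$ by first order operators with coefficients $O(\e)$. A first order bilinear form on $\partial X$ is bounded on $H^{1/2}(\partial X)$, and hence on $H^1(X)$. It follows that
\begin{equation}\label{compare}
|Q_\e(\alpha)-Q_0(\alpha)|\le C\e\|\alpha\|_\e^2.
\end{equation}

\begin{lem}\label{garding}
For $\alpha\in\cW_0$,
\[
\big|N_0(\alpha)-T_0(\alpha)-\|\alpha\|^2_\e\big|\le C\|\alpha\|\|\alpha\|_\e.
\]
Consequently $Q_0(\alpha)\ge\frac14\|\alpha\|_\e^2-C\|\alpha\|\|\alpha\|_\e$.
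\end{lem}
\begin{proof}
We may assume that $\alpha$ is smooth. We write $\approx$ for equality up to an error bounded by $C\|\alpha\|\|\alpha\|_\e$. By \eqref{bc}, for any $2$-form $\gamma$ on $\partial X$,
\begin{equation}\label{bdy}
-2\int_{\partial X}\langle\alpha,\gamma\rangle=\int_{\partial X}a\wedge\gamma\wedge\Phi_0.
\end{equation}
Expanding $N_0(\alpha)$ gives vertical, mixed and horizontal terms. The vertical ones are $\e^{-2}(\|d_f\alpha\|^2+\|d_f^*\alpha\|^2)$.

For the mixed terms put $P=d_H^*d_f+d_fd_H^*$. As $\nu$ is lifted from the base, $\iota_\nu$ anticommutes with $d_f$. Hence
\[
2\e^{-1}\big((d_H\alpha,d_f\alpha)+(d_H^*\alpha,d_f^*\alpha)\big)=2\e^{-1}(P\alpha,\alpha)-2\e^{-1}\int_{\partial X}\langle\alpha,d_fa\rangle.
\]
The second order symbol of $P$ vanishes, and $P$ commutes with functions on $B$. So $P$ is a family of first order operators on the fibres. It has bidegree $(-1,1)$, so every term of $(P\alpha,\alpha)$ contains a factor $\alpha^{1,1}$. Integrating by parts on the fibres, we can put the derivative on this factor. Since there are no harmonic $1$-forms on the fibres,
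\[
|(P\alpha,\alpha)|\le C\|\alpha\|\big(\|d_f\alpha\|+\|d_f^*\alpha\|\big).
\]
By \eqref{bdy}, the mixed terms are therefore $\approx\e^{-1}\int_{\partial X}a\wedge d_fa\wedge\Phi_0$.

For the horizontal terms, note that $d_H=\sum e^i\wedge\nabla_i$ and $d_H^*=-\sum\iota_i\nabla_i$ up to terms of order zero. Thus
\[
\|d_H\alpha\|^2+\|d_H^*\alpha\|^2\approx\sum_i\|\nabla_i\alpha\|^2+\sum_{i,j}\int_X\big(\langle\iota_i\nabla_i\alpha,\iota_j\nabla_j\alpha\rangle-\langle\iota_j\nabla_i\alpha,\iota_i\nabla_j\alpha\rangle\big).
\]
Integrate the last sum by parts in the direction $e_i$. Second derivatives occur only through the commutators $[\nabla_i,\nabla_j]$, so the interior contribution is $\approx0$. The boundary contribution is
\[
\sum_j\int_{\partial X}\big(\langle a,\iota_j\nabla_j\alpha\rangle-\langle\iota_j\alpha,\iota_\nu\nabla_j\alpha\rangle\big).
\]
The terms with $e_j=\nu$ cancel. Integrating the others by parts on $\partial X$ and using \eqref{trace}, we see that this is $\approx-2\int_{\partial X}\langle\alpha,d_Ha\rangle=\int_{\partial X}a\wedge d_Ha\wedge\Phi_0$.

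The two boundary integrals add up to $T_0(\alpha)$, which proves the first claim. The second follows from $Q_0=\frac34N_0+\frac14(N_0-T_0)+S_0$ and \eqref{trace}.
\end{proof}

\subsection{The collapsed limit}

The G\aa rding inequality gives no control of fibrewise harmonic forms in $L^2$. For these we have an explicit formula. Along $\partial B$ choose an oriented frame with $e_1=\nu$. A form \eqref{low} satisfies \eqref{bc} if and only if $v_1=0$ and $w=0$ on $\partial B$. In that case
\begin{equation}\label{alow}
a=2v_2e^3-2v_3e^2,\qquad\alpha|_{\partial X}=v_2\omega_2+v_3\omega_3.
\end{equation}

\begin{lem}\label{limit}
If $\alpha\in\cW_0$ is the fibrewise harmonic form \eqref{low}, then
\[
\|\Pi\cD\alpha\|^2+S_0(\alpha)\ge\int_B\big(6(\dv v)^2+6|\curl v|^2+|\nabla w|^2\big).
\]
\end{lem}
\begin{proof}
Let $s=\sum v_i\omega_i+w$. Then $\Pi d_H\alpha=Ds-2(\dv v)\lambda$ and $|\Pi d_H^*\alpha|=2|\curl v|$. By \eqref{gw} and \eqref{gc},
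\[
|Ds|^2=2|\nabla v|^2+2\,\mathrm{Ric}(v,v)+|\nabla w|^2+\tfrac12\sum\langle w,A_{ij}\rangle^2+2\dv\langle w,A(\cdot,v)\rangle.
\]
The last term integrates to zero because $w$ vanishes on $\partial B$. Let $\II(Y,Z)=g_B(\nabla_Y\nu,Z)$ be the second fundamental form of $\partial B$. As $v$ is tangent to $\partial B$, Bochner's formula reads
\[
\int_B\big(|\nabla v|^2+\mathrm{Ric}(v,v)\big)=\int_B\big((\dv v)^2+|\curl v|^2\big)-\int_{\partial B}\II(v,v).
\]
Hence
\[
\|\Pi\cD\alpha\|^2\ge\int_B\big(6(\dv v)^2+6|\curl v|^2+|\nabla w|^2\big)-2\int_{\partial B}\II(v,v).
\]
On $\partial X$ we have $\sigma_0=e^{23}+\omega_1$. The form $d_H\sigma_0$ is $d_f$-closed, with fibre cohomology class $\sum_{j=2,3}e^j\wedge(\sum_l\II_{jl}\omega_l+A_{1j})$. By \eqref{alow}, the fibre integral of $a\wedge\alpha\wedge d_H\sigma_0$ is
\[
\sum_{j=2,3}2\,\II(e_j,v)\,a\wedge e^j=-4\,\II(v,v)e^{23}.
\]
So $S_0(\alpha)=2\int_{\partial B}\II(v,v)$, and the boundary terms cancel.
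\end{proof}

Because of this cancellation we need no convexity assumption on $\partial B$. The lemma still leaves a null space isomorphic to $H^1(B,\R)$. To remove it, choose closed $2$-forms $\eta_1,\dots,\eta_r$ on $B$ which vanish near $\partial B$ and represent a basis of $H^2(B,\partial B;\R)$. We pull them back to $X$.

\begin{prop}\label{coercive}
There is $c>0$ such that for all small $\e$ and all $\alpha\in\cW_\e$,
\[
Q_\e(\alpha)+\sum_l(\alpha,\eta_l)^2\ge c\|\alpha\|_\e^2.
\]
\end{prop}
\begin{proof}
By \eqref{compare} it suffices to treat $Q_0$. If the claim fails, there are $\e_n\to0$ and $\alpha_n\in\cW_0$ with
\[
\|\alpha_n\|_{\e_n}=1,\qquad\limsup\Big(Q_0(\alpha_n)+\sum_l(\alpha_n,\eta_l)^2\Big)\le0.
\]
By Lemma \ref{garding}, $\|\alpha_n\|$ is bounded away from zero. Passing to a subsequence, $\alpha_n$ converges to some non-zero $\alpha\in\cW_0$, weakly in $H^1$ and strongly in $L^2(X)$ and $L^2(\partial X)$. The limit is fibrewise harmonic, so it has the form \eqref{low} with $v,w\in H^1$, and $\cD\alpha$ is independent of $\e$. Put $\gamma_n=\alpha_n-\alpha$.

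By \eqref{alow}, $a=\iota_\nu\alpha$ is pulled back from the surface $\partial B$. Thus $d'a$ has type $(2,0)$, and $d'a\wedge\Phi_0=0$ on $\partial X$. Also $T_0$ is symmetric, because $d'\Phi_0=0$. It follows that $T_0(\alpha_n)=T_0(\gamma_n)$.

Let $\chi:B\to[0,1]$ be smooth and equal to $1$ near $\partial B$. Apply Lemma \ref{garding} to $\chi\gamma_n$, which tends to zero in $L^2$ and is bounded in $\|\cdot\|_{\e_n}$. We get
\[
T_0(\alpha_n)=T_0(\chi\gamma_n)\le N_0(\chi\gamma_n)+o(1)\le2\|\chi\cD\alpha_n\|^2+2\|\chi\cD\alpha\|^2+o(1).
\]
Therefore
\[
Q_0(\alpha_n)\ge\int_X\big(1-\tfrac12\chi^2\big)|\cD\alpha_n|^2-\tfrac12\|\chi\cD\alpha\|^2+S_0(\alpha)-o(1).
\]
As $\chi$ is constant on the fibres, the first integral does not increase if we replace $\cD\alpha_n$ by $\Pi\cD\alpha_n=(\Pi d_H\alpha_n,\Pi d_H^*\alpha_n)$. This converges weakly to $\Pi\cD\alpha$. Let $n\to\infty$, and then let the support of $\chi$ shrink to $\partial B$. We obtain
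\[
\|\Pi\cD\alpha\|^2+S_0(\alpha)+\sum_l(\alpha,\eta_l)^2\le0.
\]
By Lemma \ref{limit}, $w$ is parallel, and so it is zero since it vanishes on $\partial B$. Moreover $v$ is closed, coclosed and tangent to $\partial B$, and $(\alpha,\eta_l)=-2\int_Bv\wedge\eta_l=0$ for all $l$. By Lefschetz duality $v=df$. Then $f$ is harmonic with zero normal derivative, so $v=0$. This contradicts $\alpha\ne0$.
\end{proof}

From now on $*$, $\pi_{14}$, $\Delta_\e$, $d_\e^*$ and inner products refer to $(\Phi_\e,d_\e)$. Put
\[
\mathcal X_k=\{\alpha\in\cW_\e\cap H^{k+2}:\ (d_\e^*\alpha)|_{\partial X}=0\},\qquad L\alpha=\pi_{14}\Big(\Delta_\e\alpha+\sum_l(\alpha,\eta_l)\eta_l\Big),
\]
where $|_{\partial X}$ means the pull-back to the boundary.

\begin{cor}\label{inverse}
For each $k\ge0$ there is $m_k$ such that, for small $\e$, the map $L:\mathcal X_k\to H^k(\Lambda^2_{14})$ is an isomorphism with $\|L^{-1}\|\le C_k\e^{-m_k}$.
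\end{cor}
\begin{proof}
Given $\gamma\in H^k$, Proposition \ref{coercive} and the Lax--Milgram theorem give a unique $\alpha\in\cW_\e$ with
\[
Q_\e(\alpha,\beta)+\sum_l(\alpha,\eta_l)(\beta,\eta_l)=(\gamma,\beta)\qquad\text{for all }\beta\in\cW_\e,
\]
and $\|\alpha\|_{H^1}\le C\|\gamma\|$. Extend $\nu$ smoothly to $X$. By Stokes' theorem $T(\alpha,\beta)=\int_Xd_\e b\wedge d_\e a\wedge\Phi_\e$, and $S$ is likewise an integral over $X$. So $Q_\e$ is the integral of a bilinear expression in the $1$-jets of $\alpha$ and $\beta$, with coefficients $O(\e^{-2})$. It satisfies $Q_\e(\beta)\ge c\|\beta\|^2_{H^1}-C\|\beta\|^2$ on $\cW_\e$.

In a boundary chart with a frame adapted to \eqref{bc}, the space $\cW_\e$ is defined by the vanishing of eight components on the boundary. It is thus preserved by cut-offs and tangential translations, and the usual difference quotient argument for coercive problems applies \cite{agm}. This estimates tangential derivatives. Normal derivatives are then recovered from the equation $L\alpha=\gamma$, in which the coefficient of the second normal derivative is a scalar bounded away from zero. Each of the finitely many steps costs a fixed power of the bounds on the coefficients. Hence $\|\alpha\|_{H^{k+2}}\le C_k\e^{-m_k}\|\gamma\|_{H^k}$.

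Since $b$ is arbitrary, Lemma \ref{green} gives $(d_\e^*\alpha)|_{\partial X}=0$. The same lemma shows that every solution in $\mathcal X_k$ is a weak solution, so $L$ is injective.
\end{proof}

\section{Construction of K3-fibred $G_2$-manifolds}\label{constr}

We now correct $\Phi_\e$ to a torsion-free structure and then move the fibres so that they are again coassociative.

\subsection{Solving the torsion-free equation}

The use of $\int\zeta\wedge\zeta\wedge\phi=0$ below to remove the gauge-fixing term follows an argument of Joyce for closed manifolds \cite[Section 10.3]{joy}.

\begin{prop}\label{solve}
For small $\e$ there is a $2$-form $\alpha_\e=O(\e^\infty)$, smooth in the interior of $X$, such that $R_\e(\Phi_\e+d_\e\alpha_\e)$ is torsion-free.
\end{prop}
\begin{proof}
For $\alpha\in\mathcal X_k$ with $k\ge4$, put
\[
\mathcal E=*d_\e\Theta(\Phi_\e+d_\e\alpha),\qquad\zeta=\tfrac32d_\e d_\e^*\alpha+\sum_l(\alpha,\eta_l)\eta_l.
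\]
We first solve $\pi_{14}(\mathcal E+\zeta)=0$. Let $\tau=*d_\e\Theta(\Phi_\e)=O(\e^\infty)$. By \eqref{lineq} the equation is
\begin{equation}\label{fixed}
L\alpha=-\tau+\tfrac13\langle\alpha,\tau\rangle\tau-\mathcal R(\alpha),
\end{equation}
where $\mathcal R(\alpha)=\pi_{14}*d_\e\big(\Theta(\Phi_\e+d_\e\alpha)-\Theta(\Phi_\e)-Jd_\e\alpha\big)$ and $J$ is taken at $\Phi_\e$. The space $H^{k+1}$ is an algebra. So for $\alpha,\beta$ of norm at most $\e^2$ in $H^{k+2}$,
\[
\|\mathcal R(\alpha)-\mathcal R(\beta)\|_{H^k}\le C\e^{-3}\big(\|\alpha\|_{H^{k+2}}+\|\beta\|_{H^{k+2}}\big)\|\alpha-\beta\|_{H^{k+2}}.
\]
By Corollary \ref{inverse} and the contraction mapping theorem, for small $\e$ equation \eqref{fixed} has a unique solution in the ball of radius $\e^{m_k+4}$ in $\mathcal X_k$. Its norm is at most $C\e^{-m_k}\|\tau\|_{H^k}$. By uniqueness, the solution for any given $k$ agrees with that for $k=4$ once $\e$ is small, so $\alpha=O(\e^\infty)$. It is a $C^2$ solution of a quasilinear elliptic system, so it is smooth in the interior.

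It remains to show that $\mathcal E=0$. The form $\zeta$ is $d_\e$-closed. Since $(d_\e^*\alpha)|_{\partial X}=0$, and since $\eta_l\wedge\eta_{l'}=0$ on the $3$-manifold $B$, Stokes' theorem gives
\[
\int_X\zeta\wedge\zeta\wedge\Phi_\e=0,\qquad(\mathcal E,\zeta)=\int_X\zeta\wedge d_\e\Theta(\Phi_\e+d_\e\alpha)=0.
\]
By (G1) the first equation says that $2\|\pi_7\zeta\|^2=\|\pi_{14}\zeta\|^2$, and this equals $\|\pi_{14}\mathcal E\|^2$. Applying (G3) to $\Phi_\e+d_\e\alpha$ gives $\langle\mathcal E,\iota_Y\Phi_\e\rangle=-\langle\mathcal E,\iota_Yd_\e\alpha\rangle$ for all $Y$. So $|\pi_7\mathcal E|\le\frac12|\pi_{14}\mathcal E|$ for small $\e$. Hence
\[
0=(\mathcal E,\zeta)=-\|\pi_{14}\mathcal E\|^2+(\pi_7\mathcal E,\pi_7\zeta)\le-\tfrac12\|\pi_{14}\mathcal E\|^2,
\]
and $\mathcal E=0$.
\end{proof}

\subsection{The coassociative fibres}\label{fibres}

The next proposition is a quantitative form of McLean's deformation theory \cite{mcl}.

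\begin{prop}\label{straight}
Let $U$ be an open set whose closure lies in the interior of $B$. For small $\e$ there is a torsion-free $G_2$-structure $\phi_\e$ on $\pi^{-1}(U)$ which vanishes on the fibres and satisfies $R_\e^{-1}\phi_\e=\Phi_\e+O(\e^\infty)$.
\end{prop}
\begin{proof}
Let $\phi'=R_\e(\Phi_\e+d_\e\alpha_\e)$. For $t$ near $\overline U$ and a small map $y:X_t\to T_tB$, define $\Gamma_y(x)=\exp_x(y(x))$, using the metric $g_0$ and the horizontal lift. Put
\[
\mathcal F_t(y)=\e^{-2}\Gamma_y^*\phi'.
\]
This is a closed $3$-form on $X_t$, and hence an exact one. We regard $\mathcal F_t$ as a map from $C^{k+1,1/2}$ functions of mean zero to exact $C^{k,1/2}$ forms.

Since $\Phi_\e^{0,3}=0$, the form $\mathcal F_t(0)$ and its derivatives in $t$ are $O(\e^\infty)$. The derivative of $\mathcal F_t$ at $0$ is $y\mapsto\e^{-2}d(\iota_y\phi'|_{X_t})$. In operator norm this is within $C\e^2$ of
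\[
y\mapsto d\Big(\sum y_i\omega_i\Big),
\]
which is an isomorphism by Hodge theory, because the $\omega_i$ span the harmonic self-dual forms. All derivatives of $\mathcal F$ in $(t,y)$ are bounded by $C\e^{-2}$, since $\phi'$ is bounded in every $C^l$.

The implicit function theorem gives a unique zero $y_t$ in the ball of radius $\e^3$, and $y_t$ and its derivatives in $t$ are $O(\e^\infty)$. By uniqueness it is independent of $k$ for small $\e$. The equation has injective symbol, so $y_t(x)$ is smooth in $(t,x)$ by elliptic regularity. The map $\Psi(x)=\Gamma_{y_{\pi(x)}}(x)$ differs from the identity by $O(\e^\infty)$, so it is a local diffeomorphism. Take $\phi_\e=\Psi^*\phi'$.
\end{proof}

\subsection{Holonomy and the main theorem}

Any torsion-free structure $\phi$ with coassociative fibres has a local period map $u_\phi$, given by $du_\phi(Y)=[\iota_Y\phi|_{X_t}]$, see \cite{bar}. The forms $\iota_Y\phi|_{X_t}$ are closed and self-dual \cite{mcl}. For K3 fibres $b^2_+=3$, so they give all the harmonic self-dual forms. Call a period map \emph{cylindrical} if over some ball there is a non-zero constant class which is everywhere tangent to it.

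\begin{lem}\label{hol}
Let $\phi$ be torsion-free with coassociative K3 fibres over a ball. If its holonomy is not $G_2$, then some non-zero constant class is tangent to $u_\phi$ at every point of the ball.
\end{lem}
\begin{proof}
The total space is simply connected, so if the holonomy is not $G_2$ there is a parallel unit vector field $Y$ \cite{bry1}. The form $\iota_Y\phi$ is closed, so its class $c$ on the fibres is constant. Its restriction to each fibre is self-dual and hence harmonic, so $c$ is everywhere tangent to $u_\phi$. If $c=0$ then this restriction vanishes, which means that $Y$ is tangent to the fibres. This is impossible, because the K3 surface has Euler characteristic $24$.
\end{proof}

We now drop the assumptions made at the start of Section \ref{approx}.

\begin{thm}\label{main}
Let $(X,\omega)$ be a hyperk\"ahler fibration by K3 surfaces over a connected non-compact $3$-manifold $B$ without boundary, with period map $u$. The following are equivalent.
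\begin{enumerate}
\item[(i)] The immersion $u$ is maximal.
\item[(ii)] For every relatively compact open $U\subset B$ and all sufficiently small $\e>0$, there is a torsion-free $G_2$-structure $\phi_\e$ on $\pi^{-1}(U)$ for which the fibres are coassociative and
\[
R_\e^{-1}\phi_\e=\lambda+\omega+O(\e^2)\quad\text{in every }C^l.
\]
\item[(iii)] Every point of $B$ has a neighbourhood over which there are positive forms $\phi_n$ with $d\Theta(\phi_n)=0$, and numbers $\e_n\to0$, such that $R_{\e_n}^{-1}\phi_n\to\lambda+\omega$ uniformly.
\end{enumerate}
When these hold, the structures in (ii) can be chosen so that $R_\e^{-1}\phi_\e$ has an asymptotic expansion in powers of $\e$. Their period maps satisfy $\e^{-2}du_{\phi_\e}=du+O(\e^2)$. If $u$ is not cylindrical and $U$ is connected, then $\phi_\e$ has holonomy equal to $G_2$ for all small $\e$.
\end{thm}
\begin{proof}
Assume (i). Choose a compact connected domain in $B$ with smooth boundary which contains $\overline U$ in its interior. Its boundary is non-empty because $B$ is not compact. Propositions \ref{formal}, \ref{solve} and \ref{straight} give (ii), together with the expansion. The statement about period maps follows by taking $(1,2)$-components.

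Clearly (ii) implies (iii). Assume (iii), and let $s$ be a section of $\cH$ with compact support in the given neighbourhood. Since $d_fs=0$, we have $d_\e s=d_Hs+\e Fs$. By Stokes' theorem and \eqref{mean},
\[
0=\int\Theta(R_{\e_n}^{-1}\phi_n)\wedge d_{\e_n}s\longrightarrow\int\Theta_0\wedge d_Hs=-\int\lambda\wedge\kappa\wedge s.
\]
As $s$ is arbitrary, $\kappa=0$, which is (i).

Finally fix a ball in $U$. Suppose that the holonomy over it is smaller than $G_2$ for a sequence $\e_n\to0$. Lemma \ref{hol} gives classes $c_n$ tangent to the corresponding period maps, which we normalise to have length one in a fixed norm on $H^2(K3,\R)$. A subsequence converges to a non-zero class that is tangent to $u$ throughout the ball. So $u$ is cylindrical.
\end{proof}

Little is lost by taking $B$ non-compact, since a complete maximal spacelike submanifold of $\R^{3,19}$ is an affine subspace \cite{ish}.

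The theorem can also be stated starting from the submanifold. Recall that a \emph{root} is a class in $H^2(K3,\mathbb Z)$ of square $-2$. The Torelli theorem says that the positive $3$-planes orthogonal to no root are exactly the period planes of marked hyperk\"ahler K3 surfaces of unit volume. Once the orientation of positive $3$-planes is fixed, the plane determines the marked surface up to a unique isomorphism, and these surfaces form a smooth family \cite{huy,don1}. Pulling back this family gives the following.

\begin{cor}
Let $B$ be a connected non-compact $3$-manifold and $u:\tilde B\to H^2(K3,\R)$ a maximal spacelike immersion of its universal cover, with no tangent space orthogonal to a root. Suppose that $u$ is equivariant for an affine representation of $\pi_1(B)$ whose linear part consists of lattice automorphisms preserving the orientation of positive $3$-planes. Then $u$ is the period map of a hyperk\"ahler fibration for which all the conclusions of Theorem \ref{main} hold.
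\end{cor}

\begin{rem}
The planes orthogonal to a root form a closed nowhere dense subset of the Grassmannian. So after a generic isometry of $\R^{3,19}$, every maximal submanifold satisfies the condition on roots near a given point. In particular each solution in $\R^{3,3}$ from \cite{bar} is locally also the limit of K3 fibrations. An explicit example with holonomy $G_2$ comes from the graph in $\R^{3,1}$ of the radial function with derivative $(1+r^4)^{-1/2}$. This graph is maximal, and it is not cylindrical because its second fundamental form is non-degenerate.
\end{rem}

\section{Further questions}\label{further}

\begin{enumerate}
\item A fibration of a compact manifold with holonomy $G_2$ must have singular fibres \cite{bar}. Theorem \ref{main} applies to the branched maximal sections of \cite{don1} away from a neighbourhood of the singular link. To obtain compact examples one would have to extend Proposition \ref{coercive} across the link.
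\item If a tangent space of $u$ is orthogonal to a root, the corresponding fibre is an orbifold and the constants in Section \ref{lin} degenerate. Is there a version of the theorem in this case?
\item For torus fibres the form $\lambda+\e^2\omega$ is itself torsion-free when $u$ is maximal. We do not know whether this can happen for K3 fibres when $u$ is not affine.
\end{enumerate}

\end{document}
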